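\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{openproblem}{Open Problem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\av}[1]{\operatorname{av}\!\big[#1\big]}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ang}{ang}

\title{Covering by Balls via Minimum Norm Interpolation:\\ Beyond the Coxeter--Few--Rogers Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study lower bounds on the density of coverings by equal balls in high dimension. The classical bound compares every Delone simplex with a regular one. Our approach treats the Delone simplex containing a random point as the facet selected by a minimum norm interpolator, following the analysis of Gaussian polytopes by Kur and Pathak. First, we show that every covering of $\R^n$ by unit balls has density at least
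\[
(1-o(1))\,\frac ne .
\]
This improves the 1959 bound $(1-o(1))\,n/(e\sqrt e)$ of Coxeter, Few and Rogers by the factor $\sqrt e$. Second, we show that every covering of $S^{n-1}$ by equal caps of any acute radius has density at least $n/e^2$, which proves a conjecture of B\"or\"oczky and Wintsche. The first result rests on a structural theorem: in a thin covering, a typical Delone simplex of nearly maximal circumradius is at least as far from regular as a Gaussian simplex.
\end{abstract}

\section{Introduction}

How much must equal balls overlap in order to cover space? In the plane the hexagonal arrangement is optimal. In high dimension the best known coverings come from random constructions, and the gap between them and the lower bounds has been open since the 1950s.

We call a locally finite set $X\subset\R^n$ a \emph{covering} if the closed unit balls centered at its points cover $\R^n$. Write $\omega_n$ for the volume of the unit ball, and define
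\[
\Theta(X):=\liminf_{R\to\infty}\frac{\omega_n\,\#(X\cap[-R,R]^n)}{(2R)^n},
\qquad
\vartheta_n:=\inf_X\Theta(X).
\]
No lattice structure is assumed.

\paragraph{Upper bounds.}
Rogers \cite{Rog57} proved $\vartheta_n\le(1+o(1))\,n\log n$. The leading constant was later lowered to $1/2$; see \cite{Dum07,BGLPS}.

\paragraph{Lower bounds.}
The first bounds were constants, due to Bambah and Davenport \cite{BD52} for lattices and to Erd\H os and Rogers \cite{ER53} in general. Coxeter, Few and Rogers \cite{CFR59} then proved the \emph{simplex bound}, which gives
\begin{equation}\label{eq:CFR}
\vartheta_n\ge(1-o(1))\,\frac{n}{e\sqrt e};
\end{equation}
see also \cite{Rog64}. It is the density that a tiling of space by regular simplices would give. To our knowledge, the constant in \eqref{eq:CFR} has not been improved since.

\subsection{Coverings of the sphere}

The density of a covering of $S^{n-1}$ by $N$ equal caps is $N$ times the normalized measure of one cap. B\"or\"oczky and Wintsche \cite{BW03} constructed coverings of density $O(n\log n)$ for every acute radius. They conjectured a lower bound of order $n$ for every acute radius; see also \cite{Bor04,JM20}.

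A linear bound was known at the two ends of the range. For radii $O(n^{-1/2})$ it follows from the argument of \cite{CFR59}. For radii $\pi/2-O(n^{-1/2})$ it holds because at least $n+1$ caps are needed. In between, Jones and McPartlon \cite{JM20} treated caps of measure at least $2^{-o(\sqrt n)}$, with a loss that grows as the caps shrink.

\subsection{Delone simplices}

Call a covering \emph{periodic} if it is invariant under $R\mathbb Z^n$ for some $R>0$. Its Delone cells tile $\R^n$, and each cell is inscribed in a sphere with no point of $X$ inside. Such a sphere has radius at most $1$. We cut the cells into simplices, periodically and without new vertices, and call these the \emph{Delone simplices}.

Throughout, $x$ is uniform on $\R^n/R\mathbb Z^n$ and $F=F(x)$ is the Delone simplex containing $x$. A simplex with circumcenter $o$ and circumradius $r$ has vertices $v_i=o+ru_i$, $0\le i\le n$, with unit vectors $u_i$. We write $G_{ij}:=\ip{u_i}{u_j}$.

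\subsubsection{On the relation between coverings and minimum norm interpolation}

The barycentric coordinates of $x$ in $F(x)$ minimize $\sum_v\lambda_v|v-x|^2$ over probability vectors $\lambda$ with $\sum_v\lambda_vv=x$ \cite{Raj94}. They therefore form a weighted minimum $\ell_1$-norm interpolator. On the sphere, the corresponding weights give the gauge of the convex hull of the centers.

Kur and Pathak \cite{KP26} analyzed this interpolator when the centers are Gaussian. They split the polytope into cones over its facets and pull each facet back to the canonical simplex, where the weights have an explicit law. They then separate the contributions of the height, the barycenter and the shape of the facet. Their information about the shape comes from Fleury's formula \cite{Fle12}, by which a facet is close to a Gaussian matrix.

We carry this scheme over to arbitrary centers. The law of the weights survives, because it uses only the randomness of $x$. Fleury's formula does not, and our main task is to find a substitute for it.

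\subsection{Our decomposition of the density}

Let $\ang_i(F)$ be the solid angle of $F$ at $v_i$, as a fraction of the full angle. The angles at a point of $X$ add up to at most $1$. Hence, as in \cite{CFR59},
\begin{equation}\label{eq:local}
\Theta(X)\ge\E\,\mathcal D(F),
\qquad
\mathcal D(F):=\frac{\omega_n}{\vol(F)}\sum_{i=0}^n\ang_i(F).
\end{equation}
We bound $\log(\mathcal D(F)/n)$ from below by $-3/2$ plus nonnegative terms coming from the radius, the barycenter and the shape of $F$. The shape is measured, for a small $\eta>0$, by
\[
\Psi_\eta(F):=\frac1{n+1}\sum_{i\ne j}|G_{ij}|\min\{|G_{ij}|,\eta\}.
\]
For large $n$ this is close to $0$ for a regular simplex, and close to $1$ when the $u_i$ are independent uniform directions.

\subsection{Summary of contributions}
\begin{enumerate}[label=(\roman*)]
\item Theorem~\ref{T:space} improves \eqref{eq:CFR} to $(1-o(1))\,n/e$.
\item Theorem~\ref{T:sphere} proves the conjectured linear bound on the sphere for all acute radii, with the constant $e^{-2}$.
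\item Theorem~\ref{T:shape} shows that, in a thin covering, a typical Delone simplex either has a small circumradius or satisfies $\Psi_\eta\ge1-o(1)$. This is our substitute for Fleury's formula.
\end{enumerate}

\section{Main results}

\paragraph{Notation.}
We write $|\cdot|$ for the Euclidean norm, and $\|\cdot\|_\op$, $\|\cdot\|_\HS$ for the operator and Hilbert--Schmidt norms. The uniform probability measure on $S^{n-1}$ is $\sigma$. The measure of a cap of angular radius $\psi$ is $V(\psi)$, and $T(t):=V(\arccos t)$. If a convex body $P$ has the origin in its interior, then $\|\cdot\|_P$ is its gauge and $M(P):=\int\|\theta\|_P\,d\sigma(\theta)$ is its mean norm.

\subsection{On coverings of Euclidean space}

\begin{theorem}\label{T:space}
The covering density of the Euclidean ball satisfies
\[
\liminf_{n\to\infty}\frac{\vartheta_n}{n}\ge\frac1e .
\]
\end{theorem}

\subsection{On coverings of the sphere}

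\begin{theorem}\label{T:sphere}
Let $n\ge3$, and let $P$ be the convex hull of $N$ points of $S^{n-1}$, with the origin in its interior. Then
\[
N\cdot T\Big(\frac1{M(P)}\Big)\ge\frac n{e^2}.
\]
In particular, every covering of $S^{n-1}$ by equal caps of radius $\varphi<\pi/2$ has density at least $n/e^2$.
\end{theorem}

\begin{remark}
The order $n$ is the best possible for a bound valid at all acute radii. Indeed, the vertices of a regular simplex give a covering of density less than $(n+1)/2$.
\end{remark}

\begin{remark}
Since $T(t)\le e^{-nt^2/2}$ for $t\ge0$, the theorem gives $M(P)^2\ge n/(2\log(e^2N/n))$. As $N/n\to\infty$, the leading term is the one found in \cite{KP26} for the Gaussian polytope scaled by $n^{-1/2}$.
\end{remark}

\subsection{Structural results on Delone simplices}

\begin{theorem}\label{T:shape}
For all $\eps,\eta\in(0,1)$ there is $n_0$ with the following property. If $n\ge n_0$ and $X\subset\R^n$ is a periodic covering with $\Theta(X)\le n$, then the simplex $F=F(x)$ and its circumradius $r$ satisfy
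\[
\Pr\big\{r^n\ge\tfrac12\ \text{ and }\ \Psi_\eta(F)\le1-\eps\big\}\le\eps .
\]
\end{theorem}

\subsubsection{Open problems on coverings}

We do not determine the order of $\vartheta_n$. Our proof also gains nothing from the distance between the barycenter and the circumcenter of a typical simplex.

\begin{openproblem}
Is $\vartheta_n\ge(1-o(1))\,n$? Does $\vartheta_n/n$ tend to infinity?
\end{openproblem}

\section{On the Proof of Theorem~\ref{T:space}}

\subsection{The local density of a simplex}

The next lemma turns irregularity of a simplex into density.

\begin{lemma}\label{L:simplex}
Let $0<\eta\le1/4$. Every $n$-simplex $F$ of circumradius $r$ satisfies
\[
\mathcal D(F)\ge(n+1)\,r^{-n}\exp\Big(-\frac32+\Big(\frac12-2\eta\Big)\min\{\Psi_\eta(F),1\}-C_\eta n^{-1/4}\Big),
\]
where $C_\eta$ depends only on $\eta$.
\end{lemma}

\subsection{Reduction to a Gaussian selection problem}

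Most vertices of $F(x)$ lie in a shell of width $O(1/n)$ around $x$, and this shell contains $O(n)$ centers on average. If we move $x$ by a small Gaussian vector, lying in the shell becomes a rare event for a Gaussian linear form. The next proposition says that no selection among the centers in the shell can be closer to orthonormal than a random one.

\begin{proposition}\label{P:select}
For all $1\le L\le\Lambda$ and $\eps,\eta\in(0,1)$ there are $S\ge9$ and $n_0$ such that the following holds for $n\ge n_0$. Let $(u_i)$ be a finite family of unit vectors in $\R^n$, and put $\rho_{ij}:=\ip{u_i}{u_j}$. Let $|t_i-S|\le\Lambda\sqrt S$, let $Z\sim N(0,SI_n)$, and let $\chi_i:\R^n\to\{0,1\}$ be Borel functions. Assume that:
\begin{enumerate}[label=(\alph*)]
\item $\chi_i(w)=0$ unless $|\ip{u_i}{w}-t_i|\le L$;
\item $\sum_i\Pr\{|\ip{u_i}{Z}-t_i|\le L+1\}\le\Lambda n$;
\item $\sum_i\chi_i(w)\le2n$ for all $w$, and $\sum_j\chi_j(w)\rho_{ij}^2\le\Lambda$ whenever $\chi_i(w)=1$.
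\end{enumerate}
Then
\[
\E\sum_{i,j}\chi_i(Z)\chi_j(Z)\,\rho_{ij}^2\,\one\{|\rho_{ij}|\le\eta\}
\ \ge\ \frac1n\,\E\Big(\sum_i\chi_i(Z)\Big)^2-\eps n .
\]
\end{proposition}

\subsection{Two classical inequalities}

The first is Welch's bound \cite{Wel74}. For unit vectors $u_i\in\R^n$ and real weights $c_i$,
\begin{equation}\label{eq:welch}
\sum_{i,j}c_ic_j\rho_{ij}^2=\Big\|\sum_ic_iu_iu_i^{\mathsf T}\Big\|_\HS^2\ge\frac1n\Big(\sum_ic_i\Big)^2 .
\end{equation}
The second is Talagrand's transportation inequality \cite{Tal96}. Every probability measure $\nu$ on $\R^n$ can be coupled with the standard Gaussian measure $\gamma_n$ so that the mean squared distance is at most $2\,\mathrm{KL}(\nu\,\|\,\gamma_n)$.

\subsection{Proof outline}

For $n$ weights equal to $1$, the diagonal terms alone satisfy \eqref{eq:welch}, so it says nothing about the others. It becomes informative once the selection is replaced by many small weights.

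We first smooth the selection with the heat flow, as in stochastic localization \cite{Eld13}. An entropy bound and the pigeonhole principle give a scale at which almost all of the sum in \eqref{eq:welch} comes from very small correlations.

At that scale we observe the selection through a weak Gaussian channel, a device from \cite{Eld20,EM22}. The posterior mean plays the role of a dense model in the sense of \cite{GT08}. It has small weights, and it has nearly the same quadratic form as the selection on the small correlations. Applying \eqref{eq:welch} to it proves Proposition~\ref{P:select}.

\section{Discussion}

\subsection{The rate of convergence}
The scales in the pigeonhole argument grow like a tower of exponentials. The term $o(1)$ in our Euclidean bound therefore decays very slowly, and we claim no improvement in any particular small dimension. Theorem~\ref{T:sphere} is explicit in every dimension.

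\subsection{The constant on the sphere}
The proof of Theorem~\ref{T:sphere} uses only the law of the interpolation weights, and ignores the shape of the facets. We have not extended the constant $1/e$ to caps.

\begin{thebibliography}{99}\small
\bibitem{BD52} R.~P. Bambah and H.~Davenport. The covering of $n$-dimensional space by spheres. \emph{J. London Math. Soc.} 27, 1952.
\bibitem{Bor04} K.~B\"or\"oczky, Jr. \emph{Finite Packing and Covering}. Cambridge University Press, 2004.
\bibitem{BW03} K.~B\"or\"oczky, Jr. and G.~Wintsche. Covering the sphere by equal spherical balls. In \emph{Discrete and Computational Geometry: The Goodman--Pollack Festschrift}. Springer, 2003.
\bibitem{BGLPS} B.~Bukh, J.~Gao, X.~Liu, O.~Pikhurko and S.~Sun. Covering large-dimensional Euclidean spaces by random translates of a given convex body. Preprint, 2025.
\bibitem{CFR59} H.~S.~M. Coxeter, L.~Few and C.~A. Rogers. Covering space with equal spheres. \emph{Mathematika} 6, 1959.
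\bibitem{Dum07} I.~Dumer. Covering spheres with spheres. \emph{Discrete Comput. Geom.} 38, 2007.
\bibitem{EM22} A.~El Alaoui and A.~Montanari. An information-theoretic view of stochastic localization. \emph{IEEE Trans. Inform. Theory} 68, 2022.
\bibitem{Eld13} R.~Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.} 23, 2013.
\bibitem{Eld20} R.~Eldan. Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation. \emph{Probab. Theory Related Fields} 176, 2020.
\bibitem{ER53} P.~Erd\H os and C.~A. Rogers. The covering of $n$-dimensional space by spheres. \emph{J. London Math. Soc.} 28, 1953.
\bibitem{Fle12} B.~Fleury. Poincar\'e inequality in mean value for Gaussian polytopes. \emph{Probab. Theory Related Fields} 152, 2012.
\bibitem{GT08} B.~Green and T.~Tao. The primes contain arbitrarily long arithmetic progressions. \emph{Ann. of Math.} 167, 2008.
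\bibitem{JM20} C.~Jones and M.~McPartlon. Spherical discrepancy minimization and algorithmic lower bounds for covering the sphere. In \emph{Proc. SODA}, 2020.
\bibitem{KP26} G.~Kur and R.~Pathak. Minimum norm interpolation via the local theory of Banach spaces: the role of Gaussianity. arXiv:2607.07694, 2026.
\bibitem{Raj94} V.~T. Rajan. Optimality of the Delaunay triangulation in $\R^d$. \emph{Discrete Comput. Geom.} 12, 1994.
\bibitem{Rog57} C.~A. Rogers. A note on coverings. \emph{Mathematika} 4, 1957.
\bibitem{Rog64} C.~A. Rogers. \emph{Packing and Covering}. Cambridge University Press, 1964.
\bibitem{Tal96} M.~Talagrand. Transportation cost for Gaussian and other product measures. \emph{Geom. Funct. Anal.} 6, 1996.
\bibitem{Wel74} L.~R. Welch. Lower bounds on the maximum cross correlation of signals. \emph{IEEE Trans. Inform. Theory} 20, 1974.
\end{thebibliography}

\section{Proofs}

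\subsection{Proof of Theorem~\ref{T:space}}

Let $X$ be a covering. The points of $X$ in $[-R-1,R+1]^n$ cover $[-R,R]^n$, so their translates by $2R\mathbb Z^n$ form a periodic covering. Letting $R\to\infty$ along a suitable sequence shows that it suffices to treat periodic coverings. We may also assume $\Theta(X)\le n$.

Fix $\eps\in(0,1/4)$ and take $\eta=\eps$. By Theorem~\ref{T:shape}, with probability at least $1-\eps$ we have $r^{-n}>2$ or $\Psi_\eps(F)>1-\eps$. Always $r\le1$, and $\log2>1/2$. So \eqref{eq:local} and Lemma~\ref{L:simplex} give, for large $n$,
\[
\Theta(X)\ge(1-\eps)(n+1)\exp\Big(-\frac32+\Big(\frac12-2\eps\Big)(1-\eps)-C_\eps n^{-1/4}\Big).
\]
Let $n\to\infty$ and then $\eps\to0$. \qed

\subsubsection{Proof of Lemma~\ref{L:simplex}}

By scaling we may assume $r=1$ and $v_i=u_i$. Write $\av{\cdot}$ for the average over $i\in\{0,\dots,n\}$. Put $\Psi:=\Psi_\eta(F)$ and
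\[
U:=\sum_{j=0}^nu_j,\qquad d_i:=\sum_{j\ne i}G_{ij}=\ip{u_i}{U}-1 .
\]

\paragraph{Step I: Passing to the canonical simplex.}
Fix $i$ and numbers $s_{ij}$, $j\ne i$, with $|s_{ij}|\le2\eta$ and $\sum_js_{ij}=0$. Write $|s_i|^2:=\sum_js_{ij}^2$. The cone of $F$ at $u_i$ is generated by the $n$ vectors $e_j:=(1+s_{ij})(u_j-u_i)$, whose determinant has absolute value $n!\vol(F)\prod_j(1+s_{ij})$.

Let $\lambda$ be uniform on the canonical simplex with $n$ vertices. Computing the volume of the part of the cone inside the unit ball gives
\[
\frac{\omega_n\ang_i(F)}{\vol(F)}=\prod_{j\ne i}(1+s_{ij})\cdot\E\Big|\sum_j\lambda_je_j\Big|^{-n}.
\]
Since $\E\lambda_j\lambda_k=(1+\delta_{jk})/(n(n+1))$, we have
\[
\E\Big|\sum_j\lambda_je_j\Big|^2=\frac{Q_i}{n(n+1)},\qquad Q_i:=\Big|\sum_je_j\Big|^2+\sum_j|e_j|^2 .
\]
Apply Jensen's inequality, then $\log y\le y-1$, and $\log(1+s)\ge s-(\frac12+2\eta)s^2$ for $|s|\le2\eta$. Averaging over $i$ with the arithmetic--geometric mean inequality gives
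\begin{equation}\label{eq:Dlower}
\log\frac{\mathcal D(F)}{n+1}\ge\frac n2-\frac{\av{Q_i}}{2(n+1)}-\Big(\frac12+2\eta\Big)\av{|s_i|^2}.
\end{equation}

\paragraph{Step II: The barycenter.}
Let $Q_i^0$ be the value of $Q_i$ when all $s_{ij}$ vanish. Then $Q_i^0=n^2+2n-2(n+1)d_i+|U-u_i|^2$. Also $\av{\ip{u_i}{U}}=|U|^2/(n+1)$. Hence $\av{Q_i^0}\le(n+1)(n+3)-|U|^2$, that is,
\begin{equation}\label{eq:Q0}
\frac n2-\frac{\av{Q_i^0}}{2(n+1)}\ge-\frac32+\frac{|U|^2}{2(n+1)} .
\end{equation}
This proves the lemma when $|U|^2\ge n+1$. From now on assume $|U|^2\le n+1$.

\paragraph{Step III: The shape.}
Let $f_{ij}$ be $G_{ij}$ clipped to $[-\eta,\eta]$, and let $\bar f_i:=\frac1n\sum_{j\ne i}f_{ij}$. Choose
\[
t:=\min\{1,1/\Psi\},\qquad s_{ij}:=t(f_{ij}-\bar f_i),\qquad w_i:=\sum_{j\ne i}s_{ij}u_j .
\]
We have $\av{\sum_{j\neq i}f_{ij}^2}\le\av{\sum_{j\neq i}f_{ij}G_{ij}}=\Psi$. Therefore $\av{|s_i|^2}\le t^2\Psi\le1$ and $\av{\bar f_i^2}\le\Psi/n$.

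Since $G_{ij}^2\le f_{ij}G_{ij}/\eta$, we also have $\|G\|_\op\le1+\sqrt{(n+1)\Psi/\eta}$, and so $t^2\Psi\|G\|_\op=O_\eta(\sqrt n)$. This yields
\[
\av{|w_i|^2}\le\|G\|_\op\av{|s_i|^2}=O_\eta(\sqrt n).
\]
Moreover $\av{d_i^2}\le2+2\|G\|_\op$, because $|U|^2\le n+1$. By Cauchy--Schwarz,
\[
\av{\ip{u_i}{w_i}}=t\Psi-t\av{\bar f_id_i}\ge t\Psi-O_\eta(n^{-1/4}).
\]
Expanding the squares gives
\[
Q_i-Q_i^0=-2n\ip{u_i}{w_i}+2\ip{U-u_i}{w_i}+|w_i|^2+2\sum_{j\ne i}(2s_{ij}+s_{ij}^2)(1-G_{ij}).
\]
The last term is at most $12\sqrt n\,|s_i|$. Hence $\av{Q_i-Q_i^0}\le-2nt\Psi+O_\eta(n^{3/4})$. Insert this and \eqref{eq:Q0} into \eqref{eq:Dlower}, and use $t^2\Psi\le t\Psi=\min\{\Psi,1\}$. \qed

\subsection{Proof of Theorem~\ref{T:sphere}}

We may assume that the points $v_1,\dots,v_N$ are distinct, so that all are vertices of $P$. Note that $N>n$.

\paragraph{Step I: The law of the weights.}
Triangulate the boundary of $P$ without new vertices. Every $y\in\R^n$ has a unique representation $y=\sum_i\lambda_i(y)v_i$ with nonnegative weights supported on a face of the triangulation. We have $\sum_i\lambda_i(y)=\|y\|_P$, and for almost every $y$ exactly $n$ weights are positive.

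If $\lambda_i(y)>0$, uniqueness gives $\lambda_i(y+av_i)=\lambda_i(y)+a$ for all $a\ge-\lambda_i(y)$. Also $\lambda_i>0$ near the ray through $v_i$. So on every line parallel to $v_i$, the function $\lambda_i$ has the form $a\mapsto(a-b)_+$.

Write $\theta=\cos\psi\,v_i+\sin\psi\,e$, with $e\perp v_i$ a unit vector. By homogeneity there is $\beta_i(e)\in(0,\pi)$ such that
\[
\lambda_i(\theta)=\ell_{\beta_i(e)}(\psi),\qquad
\ell_\beta(\psi):=(\cos\psi-\cot\beta\,\sin\psi)_+=\frac{(\sin(\beta-\psi))_+}{\sin\beta}.
\]
Under $\sigma$, the variables $\psi$ and $e$ are independent, and $\psi$ has law $dV\propto\sin^{n-2}\psi\,d\psi$. With $W(\beta):=\int\ell_\beta\,dV$, we obtain
\begin{equation}\label{eq:two}
\sum_i\E V(\beta_i)=n,\qquad\sum_i\E W(\beta_i)=M(P).
\end{equation}

\paragraph{Step II: Convexity.}
Differentiation gives
\[
\frac{dW}{dV}=\frac1{\sin^n\beta}\int_0^\beta\sin^{n-1}\psi\,d\psi .
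\]
This is nondecreasing on $(0,\pi)$, because
\[
n\cos\beta\int_0^\beta\sin^{n-1}\psi\,d\psi\le n\int_0^\beta\cos\psi\,\sin^{n-1}\psi\,d\psi=\sin^n\beta .
\]
So $W$ is a convex function of $V$. Define $\beta$ by $V(\beta)=n/N$. Jensen's inequality and \eqref{eq:two} give $M(P)\ge NW(\beta)=nW(\beta)/V(\beta)$.

The reduction formula for $\int\sin^n\psi\,d\psi$ shows that $\int\ell_\beta\cos\psi\,dV=V(\beta)/n$. Let $\E_*$ denote expectation under the probability measure $\ell_\beta\,dV/W(\beta)$. We have shown that
\[
1/M(P)\le\E_*\cos\psi .
\]

\paragraph{Step III: From heights to measures.}
The function $T$ is decreasing. For $n\ge3$ it is log-concave, being the tail of a density proportional to $(1-t^2)^{(n-3)/2}$. Hence
\[
T(1/M(P))\ge\exp\big(\E_*\log V(\psi)\big)=V(\beta)\,e^{-\E_*y},\qquad y:=\log\frac{V(\beta)}{V(\psi)} .
\]
It remains to show $\E_*y\le2$. Since $V$ is log-concave, $y$ is an increasing convex function of $\beta-\psi$ that vanishes at $0$. Also $\sin(\beta-\psi)/(\beta-\psi)$ decreases in $\beta-\psi$. So $\ell_\beta/y$ is a nonincreasing function of $y$.

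Under $dV/V(\beta)$ on $(0,\beta)$, the variable $y$ is standard exponential. Under $\E_*$ it therefore has the density $ye^{-y}$ multiplied by a nonincreasing factor. By Chebyshev's association inequality, $\E_*y\le\int_0^\infty y^2e^{-y}dy=2$. This proves the first claim.

If the caps of radius $\varphi<\pi/2$ around the $v_i$ cover the sphere, then $P$ contains the centered ball of radius $\cos\varphi$. So $1/M(P)\ge\cos\varphi$, and $V(\varphi)\ge T(1/M(P))$. \qed

\subsection{Proof of Theorem~\ref{T:shape}}

We use Proposition~\ref{P:select}, which is proved in Section~\ref{S:missing}. Let $\mathcal B$ be the event in the theorem, let $p:=\Pr(\mathcal B)$, and let $\gamma:=\eps^2/10$. We choose constants in the order $L,\Lambda,S$, and then take $n$ large. Implied constants may depend on all three.

\paragraph{Step I: The vertices lie in a thin shell.}
Put $\xi_v(x):=\frac n2(|v-x|^2-1)$. For every real $t$,
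\begin{equation}\label{eq:count}
\E\,\#\{v\in X:\xi_v(x)\le t\}=\Theta(X)\,(1+2t/n)_+^{n/2}\le ne^t .
\end{equation}
Let $\lambda_0,\dots,\lambda_n$ be the barycentric coordinates of $x$ in $F$, and write $\xi_i:=\xi_{v_i}(x)$. The vector $\lambda$ is uniform on the canonical simplex. Since $\sum_i\lambda_i|v_i-x|^2=r^2-|x-o|^2\le1$, we have $\sum_i\lambda_i\xi_i\le0$. By Cauchy--Schwarz and \eqref{eq:count},
\[
\E\sum_i\lambda_i|\xi_i|\le2\,\E\sum_i\lambda_i(\xi_i)_-\le2\Big(\frac2{n+2}\Big)^{1/2}(2n)^{1/2}\le4 .
\]
Also $\Pr\{\lambda_i\le1/(n\sqrt L)\}\le1/\sqrt L$. Treating small and large $\lambda_i$ separately, we get
\begin{equation}\label{eq:shell}
\E\,\#\{i:|\xi_i|>L\}\le6n/\sqrt L .
\end{equation}
Call a vertex $v_i$ of $F$ \emph{good} if $|\xi_i|\le L$ and $\sum_jG_{ij}^2\le L$. On $\mathcal B$ we have $\sum_{i,j}G_{ij}^2\le(n+1)(1+1/\eta)$. So on $\mathcal B$ the second condition fails for at most $(n+1)(1+1/\eta)/L$ vertices.

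\paragraph{Step II: A Gaussian displacement.}
Put $\Lambda:=2e^{L+3}/\gamma$. Take $S$ from Proposition~\ref{P:select} with parameters $(L+1,\Lambda,\gamma,\eta/2)$. Write $x=x_0+Z/n$, where $x_0$ is uniform and $Z\sim N(0,SI_n)$ is independent of $x_0$. Modulo the period, $x$ is uniform and independent of $Z$. We have
\begin{equation}\label{eq:move}
\xi_v(x)=\xi_v(x_0)-\ip{v-x_0}{Z}+\frac{|Z|^2}{2n},
\qquad
\xi_v(x_0)=\xi_v(x)+\ip{v-x}{Z}+\frac{|Z|^2}{2n}.
\end{equation}
For fixed $x_0$, define
\[
\mathcal I:=\{v\in X:|\xi_v(x_0)-S/2|\le L\sqrt S\},\qquad
u_v:=\frac{v-x_0}{|v-x_0|},\qquad t_v:=\xi_v(x_0)+\frac S2 .
\]
For $v\in\mathcal I$ we have $|t_v-S|\le L\sqrt S$ and $|v-x_0|=1+O(1/n)$. Let $\mathcal E:=\{\big||Z|^2/n-S\big|\le1\}$, whose probability tends to $1$. On $\mathcal E$, the first identity in \eqref{eq:move} gives
\begin{equation}\label{eq:lin}
\big|\xi_v(x)-(t_v-\ip{u_v}{Z})\big|\le1\qquad(v\in\mathcal I).
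\end{equation}
For $v\in\mathcal I$, set $\chi_v(Z)=1$ if $\mathcal E$ and $\mathcal B$ hold and $v$ is a good vertex of $F(x)$. Otherwise set $\chi_v(Z)=0$.

\paragraph{Step III: The hypotheses of the proposition.}
Hypothesis (a), with $L+1$ in place of $L$, follows from \eqref{eq:lin}.

Suppose $\chi_v=\chi_w=1$. Then $r^2=1+O(1/n)$ and $G_{vw}=1-|v-w|^2/(2r^2)$. Consequently
\begin{equation}\label{eq:rhoG}
\rho_{vw}:=\ip{u_v}{u_w}=G_{vw}+O(1/n).
\end{equation}
So the row sums in (c) are at most $(\sqrt L+O(n^{-1/2}))^2\le\Lambda$, and (c) holds.

For (b), condition on a value of $\ip{u_v}{Z}$ within $L+2$ of $t_v$. Such values are bounded independently of $n$, so $\mathcal E$ still has conditional probability at least $1/2$. On $\mathcal E$ we then have $\xi_v(x)\le L+3$. By \eqref{eq:count}, the sum in (b) has mean at most $2e^{L+3}n$ over $x_0$. By Markov's inequality, (b) holds outside a set of $x_0$ of probability $\gamma$.

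Let $\mathcal N:=\sum_v\chi_v$. On the exceptional set we use $\mathcal N^2/n\le4n$. The proposition then gives
\begin{equation}\label{eq:applied}
\E\sum_{v,w}\chi_v\chi_w\rho_{vw}^2\one\{|\rho_{vw}|\le\eta/2\}\ge\frac1n\E\mathcal N^2-5\gamma n .
\end{equation}

\paragraph{Step IV: Conclusion.}
Fix $x$ and a good vertex $v$. Since $|v-x|^2\le2$, Chebyshev's inequality shows that $|\ip{v-x}{Z}|\le L\sqrt S/2$ except with probability $8/L^2$. If this bound and $\mathcal E$ hold, then $v\in\mathcal I$, by the second identity in \eqref{eq:move} and $S\ge9$. Together with Step I,
\[
\E\big[(n+1)\one_{\mathcal B}-\mathcal N\big]\le\frac{6n}{\sqrt L}+(n+1)\Big(\frac{1+1/\eta}{L}+\frac8{L^2}+\Pr(\mathcal E^c)\Big).
\]
We choose $L$, depending only on $\eps$ and $\eta$, so that this is at most $\gamma n$ for large $n$. Since $0\le\mathcal N\le(n+1)\one_{\mathcal B}$, it follows that $\E\mathcal N^2/n\ge pn-4\gamma n$.

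By \eqref{eq:rhoG}, a pair counted on the left of \eqref{eq:applied} has $v\ne w$ and $|G_{vw}|\le\eta$. On $\mathcal B$ the sum is therefore at most $\big(\sqrt{(n+1)(1-\eps)}+O(1)\big)^2$, and off $\mathcal B$ it vanishes. Thus
\[
p(1-\eps)n+O(\sqrt n)\ge pn-9\gamma n .
\]
For large $n$ this gives $p\eps\le10\gamma=\eps^2$. \qed

\subsection{Missing parts from the proof of Theorem~\ref{T:shape}}\label{S:missing}

It remains to prove Proposition~\ref{P:select}. Here $C$ denotes constants depending only on $\Lambda$. We discard the indices for which $\chi_i=0$ almost everywhere.

\subsubsection{Preliminaries}

Let $(B_t)$ be a Brownian motion in $\R^n$ with $B_S=Z$, and let $g\sim N(0,I_n)$. For $0<s\le S$ define
\[
q_i(z):=\E\chi_i(z+\sqrt s\,g),\qquad
\bar q_i(z):=\Pr\{|\ip{u_i}{z+\sqrt s\,g}-t_i|\le L+1\}.
\]
We call $s$ the \emph{scale}, and always evaluate these functions at $z=B_{S-s}$. They are smooth, satisfy $0<q_i\le\bar q_i$, and are martingales in the time $S-s$. Also $\sum_iq_i\le2n$ and $\E\sum_i\bar q_i\le\Lambda n$. Write
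\[
\nabla q_i=q_i(\alpha_iu_i+p_i),\qquad p_i\perp u_i .
\]
For a bounded function $\phi$ on $[-1,1]$, put
\[
\mu_s(\phi):=\frac1n\E\sum_{i,j}q_iq_j\rho_{ij}^2\phi(\rho_{ij}),\qquad
h(s):=\frac1n\E\sum_iq_i|p_i|^2 .
\]

\begin{lemma}\label{L:apriori}
The following hold.
\begin{enumerate}[label=(\roman*)]
\item At every scale and every point, the matrix $(\sqrt{q_iq_j}\,\rho_{ij}^2)$ has operator norm at most $\Lambda$. In particular $\sum_{i,j}q_iq_j\rho_{ij}^2\le2\Lambda n$.
\item The function $s\mapsto\mu_s(1)$ is nonincreasing.
\item $\E\sum_iq_i|\alpha_i-1|^m\le Cns^{-m/2}$ for $m=2,4$.
\item $\int_0^Sh(s)\,ds\le\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Regard $U_i:=u_iu_i^{\mathsf T}$ as a vector in $\R^{n^2}$, so that $\ip{U_i}{U_j}=\rho_{ij}^2$. For weights $c_i\ge0$, the matrix $(\sqrt{c_ic_j}\rho_{ij}^2)$ has the same norm as the operator $\sum_ic_iU_i\otimes U_i$. For $c_i=\chi_i(w)$ this norm is at most $\Lambda$, by the row sums in (c). The operator is linear in the weights, so the bound passes to averages over $w$.

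(ii) We have $n\mu_s(1)=\E\|\sum_iq_iU_i\|_\HS^2$, and $\sum_iq_iU_i$ is a martingale in $S-s$.

(iii) Differentiating the Gaussian density gives
\begin{equation}\label{eq:alpha}
\alpha_i=\E\big[\ip{u_i}{Z-z}/s\ \big|\ z,\ \chi_i(Z)=1\big].
\end{equation}
By Jensen's inequality, $\E q_i|\alpha_i-1|^m\le\E\chi_i(Z)\,|\ip{u_i}{Z-z}/s-1|^m$. Given $Z$, the variable $\ip{u_i}{Z-z}/s$ is Gaussian with mean $\ip{u_i}{Z}/S$ and variance at most $1/s$. When $\chi_i(Z)=1$, this mean is within $2\Lambda/\sqrt S\le2\Lambda/\sqrt s$ of $1$. Now sum over $i$.

(iv) By It\^o's formula, the process $q_i\log(q_i/\bar q_i)$ has drift $\frac12q_i|\nabla\log q_i-\nabla\log\bar q_i|^2$. This is at least $\frac12q_i|p_i|^2$, because $\nabla\bar q_i$ is parallel to $u_i$. The process is bounded, with values in $[-\bar q_i/e,0]$. Hence $\int_0^S\E q_i|p_i|^2ds\le(2/e)\E\bar q_i$. Sum over $i$.
\end{proof}

\subsubsection{Step I: Evolution of the pair correlations}

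The next lemma says that, where $h$ is small, the mass of the pairs with correlation $\rho$ varies like $e^{-\rho s}$.

\begin{lemma}\label{L:evolve}
Let $\phi_s(\rho):=\phi(\rho)e^{\rho s}$ with $\phi$ bounded. Put $A_s:=\sup_\rho|\phi_s(\rho)|$ and $A_s':=\sup_\rho|\rho\,\phi_s(\rho)|$. For $1\le s\le S$,
\[
\Big|\frac d{ds}\mu_s(\phi_s)\Big|\le C\Big(A_sh(s)+\sqrt{A_sA_s'h(s)}+\frac{A_s'}{\sqrt s}\Big).
\]
\end{lemma}

\begin{proof}
Put $k_{ij}:=\rho_{ij}^2\phi_s(\rho_{ij})$. By It\^o's formula, $\frac d{ds}\E q_iq_j=-\E\ip{\nabla q_i}{\nabla q_j}$. Therefore
\[
n\frac d{ds}\mu_s(\phi_s)=-\E\sum_{i,j}q_iq_jk_{ij}\Big[(\alpha_i\alpha_j-1)\rho_{ij}+2\alpha_i\ip{u_i}{p_j}+\ip{p_i}{p_j}\Big].
\]
Write $\alpha_i\alpha_j-1=(\alpha_i-1)\alpha_j+(\alpha_j-1)$. By Lemma~\ref{L:apriori}(i) and (iii), the first term contributes at most $CA_s'n/\sqrt s$ in absolute value. By (i), the third contributes at most $\Lambda A_snh(s)$.

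The second term equals $2\E\sum_jq_j\ip{w_j}{p_j}$, where $w_j:=\sum_iq_ik_{ij}\alpha_iu_i$. Define the matrices
\[
\widehat K:=(\sqrt{q_iq_j}\,k_{ij}),\qquad\widehat G:=(\sqrt{q_iq_j}\,\alpha_i\alpha_j\rho_{ij}).
\]
Then
\[
\sum_jq_j|w_j|^2=\tr(\widehat G\widehat K^2)\le\|\widehat G\|_\HS\,\|\widehat K\|_\op\,\|\widehat K\|_\HS .
\]
By (i), we have $\|\widehat K\|_\op\le\Lambda A_s$, $\|\widehat K\|_\HS^2\le2\Lambda n(A_s')^2$ and $\|\widehat G\|_\HS^2\le\Lambda\sum_iq_i\alpha_i^4$. With (iii), this gives $\E\sum_jq_j|w_j|^2\le CA_sA_s'n$. Cauchy--Schwarz completes the proof.
\end{proof}

\subsubsection{Step II: A scale at which large correlations are negligible}

\begin{lemma}\label{L:scale}
Let $\eps_1>0$ and $a_1\ge9$, and let $\eta_*:[1,\infty)\to(0,1)$ be any function. There are scales $a_1<\dots<a_m<S$, depending only on $\eps_1,a_1,\eta_*$ and $\Lambda$, with the following property. For every system satisfying the assumptions of Proposition~\ref{P:select} with this $S$, some $a\in\{a_1,\dots,a_m\}$ satisfies
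\[
\mu_a\big(\one\{|\rho|>\eta_*(a)\}\big)\le\eps_1 .
\]
\end{lemma}

\begin{proof}
Choose $K\ge2$ with $4\Lambda e^{-K/2}+2\Lambda/K\le\eps_1/2$. Let $\delta\in(0,1)$ be small and $b_*$ large; both are fixed at the end in terms of $K,\Lambda,\eps_1$. Put $m:=\lceil3\Lambda/\delta\rceil$ and define
\[
b_k:=\max\{2a_k,\ K/\eta_*(a_k),\ b_*\},\qquad a_{k+1}:=2Kb_k,\qquad S:=a_{m+1}.
\]
By Lemma~\ref{L:apriori} and the pigeonhole principle, some $k\le m$ satisfies
\begin{equation}\label{eq:plateau}
\int_{a_k}^{a_{k+1}}h(s)\,ds+\mu_{a_k}(1)-\mu_{a_{k+1}}(1)\le\delta .
\end{equation}
Set $a:=a_k$. For $b\in[b_k,2b_k]$, let $J:=[-K/b,K/b]$.

\emph{Correlations outside $J$ are negligible at scale $b$.}
Apply Lemma~\ref{L:evolve} twice: to $\one\{\rho>K/b\}e^{\rho(s-b)}$ for $s\in[b/2,b]$, and to $\one\{\rho<-K/b\}e^{\rho(s-b)}$ for $s\in[b,3b/2]$. In both cases $A_s\le1$ and $A_s'\le\min\{1,|s-b|^{-1}\}$. At the endpoint other than $b$, the test function is at most $e^{-K/2}$. Hence
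\[
\mu_b(\one_{J^c})\le4\Lambda e^{-K/2}+C\Big(\delta+\int_{b/2}^{3b/2}\sqrt{\frac{h(s)}{|s-b|}}\,ds+\frac{\log b}{\sqrt b}\Big).
\]
By Fubini's theorem, the average of the integral over $b\in[b_k,2b_k]$ is at most
\[
\frac4{\sqrt{b_k}}\int_{b_k/2}^{3b_k}\sqrt{h(s)}\,ds\le7\sqrt\delta .
\]
We may therefore fix $b\in[b_k,2b_k]$ such that
\begin{equation}\label{eq:tail}
\mu_b(\one_{J^c})\le4\Lambda e^{-K/2}+C\big(\sqrt\delta+b^{-1/4}\big).
\end{equation}

\emph{Correlations inside $J$ persist down to scale $a$.}
The function $f(s):=\mu_b(\one_Je^{\rho(b-s)})$ is nonnegative and convex. Fix $s_*\in[a,Kb]$ and apply Lemma~\ref{L:evolve} to $\one_Je^{\rho(s-s_*)}$, for $s$ between $s_*$ and $b$. Here $A_s\le e^{K^2}$ and $A_s'\le Ke^{K^2}/b$. Integrating and using \eqref{eq:plateau} gives
\[
|\mu_{s_*}(\one_J)-f(s_*)|\le\zeta:=C_{K,\Lambda}\big(\sqrt\delta+b^{-1/2}\big).
\]
The point $b$ is a convex combination of $a$ and $Kb$, with weight at most $1/K$ on $Kb$. So
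\begin{equation}\label{eq:persist}
\mu_b(\one_J)=f(b)\le f(a)+\frac{f(Kb)}K\le\mu_a(\one_J)+\frac{2\Lambda}K+2\zeta .
\end{equation}

By \eqref{eq:plateau} and monotonicity, $\mu_a(1)\le\mu_b(1)+\delta$. Combining this with \eqref{eq:persist} gives
\[
\mu_a(\one_{J^c})\le\delta+\mu_b(\one_{J^c})+\frac{2\Lambda}K+2\zeta .
\]
By \eqref{eq:tail}, the right side is at most $\eps_1$ once $\delta$ is small and $b_*$ is large. Finally, $K/b\le\eta_*(a)$.
\end{proof}

\subsubsection{Step III: A dense model for the selection}

We prove the proposition with $15\eps$ in place of $\eps$, which suffices. For $a\ge1$ and a standard normal variable $g_1$, define
\[
\kappa(a):=\frac\eps\Lambda\min_{|y|\le2a+\Lambda}\Pr\{|\sqrt a\,g_1-y|\le1\},\qquad
\tau(a):=\frac1\Lambda\Big(\frac{\eps\kappa(a)}{4a}\Big)^2,
\]
\[
\eta_*(a):=\min\Big\{\eta,\ \frac{\eps\kappa(a)}2\sqrt{\frac{\tau(a)}\Lambda}\Big\}.
\]
Apply Lemma~\ref{L:scale} with this $\eta_*$, with $\eps_1:=\eps^3/\Lambda^2$, and with $a_1\ge9$ so large that the bound of Lemma~\ref{L:apriori}(iii) for $m=2$ is at most $\eps n$ at all scales $s\ge a_1$. This determines $S$. We work at the scale $a$ given by the lemma, and drop $a$ from the notation $\kappa,\tau,\eta_*$.

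\paragraph{Restricting the indices.}
Given $z=B_{S-a}$, let
\[
\mathcal P:=\{i:\ q_i\ge(\eps/\Lambda)\bar q_i,\ |\alpha_i|\le2\}.
\]
By (b) and the choice of $a_1$,
\begin{equation}\label{eq:pool}
\E\sum_{i\notin\mathcal P}\chi_i(Z)=\E\sum_{i\notin\mathcal P}q_i\le2\eps n .
\end{equation}
For $i\in\mathcal P$, hypothesis (a) and \eqref{eq:alpha} give $|t_i-\ip{u_i}{z}|\le2a+L$. Hence $q_i\ge\kappa$, and so
\begin{equation}\label{eq:poolsize}
\#\mathcal P\le\frac{2n}\kappa,\qquad\sum_{i,j\in\mathcal P}\rho_{ij}^2\le\frac{2\Lambda n}{\kappa^2}.
\end{equation}
Until the last paragraph, $z$ is fixed and all indices lie in $\mathcal P$. Write $Z=z+\sqrt a\,g$ and $\chi:=(\chi_i(Z))_{i\in\mathcal P}$. With an independent standard Gaussian vector $g''\in\R^{\mathcal P}$, put
\[
Y:=\sqrt\tau\,\chi+g'',\qquad y:=\E[\chi\mid Y],\qquad\tilde y_i:=\min\{y_i,\bar q_i\}.
\]

\paragraph{The model has small weights.}
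The mutual information between $g$ and $Y$ is at most $\frac\tau2\E|\chi|^2\le\tau n$. Apply Talagrand's inequality conditionally on $Y$. This gives a standard Gaussian vector $g'$, independent of $Y$, with $\E|g-g'|^2\le2\tau n$. The matrix $\Sigma:=\E(g-g')(g-g')^{\mathsf T}$ satisfies $\Sigma\preceq4I$, so $\|\Sigma\|_\HS^2\le8\tau n$.

If $\chi_i=1$, then either $|\ip{u_i}{z+\sqrt a\,g'}-t_i|\le L+1$ or $\sqrt a\,|\ip{u_i}{g-g'}|>1$. The first event has probability $\bar q_i$ given $Y$. Hence, by \eqref{eq:poolsize},
\begin{equation}\label{eq:dense}
\E\sum_i(y_i-\tilde y_i)\le a\sum_iu_i^{\mathsf T}\Sigma u_i
\le a\,\frac{\sqrt{2\Lambda n}}\kappa\sqrt{8\tau n}=\eps n .
\end{equation}

\paragraph{The model preserves the quadratic form.}
Let $\Gamma:=\E\,\mathrm{Cov}(\chi\mid Y)$. The estimator $Y/\sqrt\tau$ of $\chi$ has error covariance $I/\tau$, so $\Gamma\preceq I/\tau$. Also $\tr\Gamma\le2n$. Thus $\|\Gamma\|_\HS^2\le2n/\tau$. Define
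\[
H_{ij}:=\rho_{ij}^2\one\{|\rho_{ij}|\le\eta_*\}-\frac1n .
\]
By \eqref{eq:poolsize}, $\|H\|_\HS\le(\eta_*\sqrt{2\Lambda n}+2)/\kappa$. Therefore
\begin{equation}\label{eq:form}
\big|\E\chi^{\mathsf T}H\chi-\E y^{\mathsf T}Hy\big|=|\tr(H\Gamma)|\le\eps n+\frac2\kappa\sqrt{\frac{2n}\tau}\le2\eps n .
\end{equation}
The last step holds for $n\ge n_0$, since $a$ belongs to a finite set fixed in advance.

\paragraph{Conclusion.}
We have $0\le\tilde y_i\le y_i$, $\tilde y_i\le(\Lambda/\eps)q_i$ and $\sum_iy_i\le2n$. Welch's bound \eqref{eq:welch}, applied to $\tilde y$, gives
\[
y^{\mathsf T}Hy\ge-4\sum_i(y_i-\tilde y_i)-\frac{\Lambda^2}{\eps^2}\sum_{i,j}q_iq_j\rho_{ij}^2\one\{|\rho_{ij}|>\eta_*\}.
\]
Now take expectations, including over $z$. By \eqref{eq:dense}, \eqref{eq:form} and Lemma~\ref{L:scale}, we get $\E\chi^{\mathsf T}H\chi\ge-7\eps n$.

Finally, restore the indices outside $\mathcal P$ and replace $\eta_*$ by $\eta$. This can only increase the left side in the proposition. It increases $\frac1n\E(\sum_i\chi_i)^2$ by at most $4\E\sum_{i\notin\mathcal P}\chi_i$, which is at most $8\eps n$ by \eqref{eq:pool}. The total error is $15\eps n$. This proves Proposition~\ref{P:select}, and with it Theorems~\ref{T:shape} and~\ref{T:space}. \qed

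\end{document}
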